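\documentclass[final]{siamart171218}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newsiamremark{remark}{Remark}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Asymptotic Dimension of Hilbert Geometries and Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every $n$-dimensional Hilbert geometry has asymptotic dimension and Nagata dimension equal to $n$, with a constant that depends on $n$ alone. This settles the higher dimensional case of a problem solved in the plane by Mineyama and Oguni. Order intervals give a rough embedding into the positive definite matrices, and hence a finite bound. Straight simplices, suitably parametrized, then allow the bound to be lowered one unit at a time. The lowering step applies to other spaces as well. It shows that the fundamental group of a closed smooth aspherical $n$-manifold has asymptotic dimension either $n$ or infinity, and that the mapping class group of a closed surface of genus $g\geq2$ has asymptotic dimension $4g-5$ or $4g-4$.
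\end{abstract}

\section{Introduction}

Cut the real line into consecutive intervals of length $2s$. A set of diameter at most $s$ then meets at most two of them. In the plane, bricks laid in staggered rows achieve the number three. In $\R^n$ one can achieve $n+1$, and Lebesgue's covering theorem shows that no cover by uniformly bounded sets does better.

The same count makes sense in any metric space $X$. A cover of $X$ has \emph{$s$-multiplicity} at most $m$ if every set of diameter at most $s$ meets at most $m$ of its members. The \emph{asymptotic dimension} $\asdim X$ \cite{Gromov} is the least $k$ such that, for every $s>0$, there is a cover of $s$-multiplicity at most $k+1$ whose members have diameter at most some $D(s)<\infty$. The \emph{Nagata dimension} $\dim_NX$ is defined in the same way with the requirement $D(s)=cs$. Thus $\asdim X\leq\dim_NX$. Finiteness of the first invariant implies the coarse Baum--Connes conjecture for proper spaces \cite{Yu}, and finiteness of the second yields Lipschitz extension theorems \cite{LS}.

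We are interested in these invariants for the Hilbert geometry of a bounded convex domain $\Omega\subset\R^n$. A simplex gives a normed space, an ellipsoid gives hyperbolic space, and a slice of the cone of positive definite matrices gives a symmetric space with a Finsler metric. A general domain has no symmetry and is not Gromov hyperbolic. Mineyama and Oguni \cite{MO} began the study of its coarse invariants. They proved that $\asdim\Omega=2$ when $n=2$, and deduced the coarse Baum--Connes conjecture in that case. For $n\geq3$ they obtained the coarse Novikov conjecture under a hypothesis on the boundary, and the asymptotic dimension was left undetermined.

Their problem is an instance of a question that goes back to Gromov \cite{Gromov}: must a uniformly contractible $n$-manifold, such as the universal cover of a closed aspherical manifold, have asymptotic dimension $n$? The answer is yes for hyperbolic groups \cite{BL}, for quotients of connected Lie groups by maximal compact subgroups \cite{CG}, for pinched negative curvature \cite{LS}, and for Hadamard $3$-manifolds \cite{JL}. Sapir \cite{Sapir} constructed closed aspherical manifolds whose fundamental groups have infinite asymptotic dimension. To our knowledge, it has remained open whether a finite value larger than $n$ can occur. Dranishnikov \cite{Dr} proved that $\cd\Gamma\leq\asdim\Gamma$ for groups with a finite classifying space. He also showed that a finite asymptotic dimension is detected by cohomology with \emph{bounded} integral cochains. The difficulty lies in that bound, since the number of unit cells in a ball of radius $s$ grows with $s$.

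Our starting point is the treatment of matrix midranges by Mostajeran, Grussler, and Sepulchre \cite{MGS}. They write a ball in Thompson's metric as an order interval $e^{-t}Y\preceq X\preceq e^tY$, and they replace the Riemannian midpoint of $A$ and $B$ by the linear combination
\begin{equation}\label{eq:star}
A*B=\frac{B+\sqrt{\lambda_{\min}\lambda_{\max}}\,A}{\sqrt{\lambda_{\min}}+\sqrt{\lambda_{\max}}},
\end{equation}
where $\lambda_{\min},\lambda_{\max}$ are the extreme eigenvalues of $BA^{-1}$. This is the midpoint of a geodesic of Nussbaum \cite{Nussbaum}, which runs along a projective line with exponentially varying weights. Neither device needs more than the order of the cone. We use the first to compare any Hilbert geometry with the positive definite matrices. We extend the second from two points to many, and obtain simplices that are efficient for the metric and straight for the linear structure. Straight segments and simplices have recently served other purposes in \cite{DSZ,Tamburelli}.

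\subsection{Paper organization and contributions}
In \cref{sec:straight} we construct the straight simplices and prove that Hilbert geometries have finite Nagata dimension. In \cref{sec:lower} we show that such simplices allow the multiplicity of a cover to be reduced by one. The obstruction theory there follows \cite{Dr}. Rounding a bounded real primitive to an integral one is a known device in quantitative topology \cite{CDMW}. The new step is the construction of the real primitive, with a bound independent of the scale. In \cref{sec:dimension} we draw three conclusions.
\begin{enumerate}
\item Every $n$-dimensional Hilbert geometry has $\asdim\Omega=\dim_N\Omega=n$ (\cref{thm:hilbert}).
\item A closed smooth aspherical $n$-manifold $M$ has $\asdim\pi_1M\in\{n,\infty\}$ (\cref{thm:aspherical}).
\item For a finite aspherical complex of dimension $n$, the asymptotic dimension of the fundamental group is at most $n+1$ or infinite (\cref{thm:aspherical}). We do not know whether $n+1$ can occur.
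\end{enumerate}

\section{Straight simplices in Hilbert geometry}
\label{sec:straight}

Let $n\geq1$, and let $C\subset\R^{n+1}$ be a closed pointed convex cone with nonempty interior $C^\circ$. Write $x\leq y$ if $y-x\in C$. For $x,y\in C^\circ$ set
\begin{equation*}
M(x/y)=\min\{t:x\leq ty\}=\sup_\lambda\frac{\lambda(x)}{\lambda(y)},
\end{equation*}
where $\lambda$ ranges over the nonzero linear functionals that are nonnegative on $C$. The Thompson and Hilbert distances are
\begin{equation*}
d_T(x,y)=\log\max\{M(x/y),M(y/x)\},\qquad d_H(x,y)=\log\bigl(M(x/y)M(y/x)\bigr).
\end{equation*}
Fix a linear functional $\ell$ that is positive on $C\setminus\{0\}$, and let $\Omega=\{x\in C^\circ:\ell(x)=1\}$. Every bounded convex domain in $\R^n$ arises in this way. The space $(\Omega,d_H)$ is proper, its line segments are geodesics, and its metric is locally bi-Lipschitz to the Euclidean one \cite{LN}. We have $d_H\leq2d_T$ on $C^\circ$. On $\Omega$ we have $M(x/y)\geq1$, and therefore
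\begin{equation}\label{eq:compare}
d_T\leq d_H\leq 2d_T\quad\text{on }\Omega.
\end{equation}
Each $x\in C^\circ$ defines a norm $\|\xi\|_x=\min\{t:-tx\leq\xi\leq tx\}$, whose unit ball is the order interval $[-x,x]$. Along a smooth path $y$ in $C^\circ$ we have $|(\log\lambda(y))'|\leq\|y'\|_y$. Hence the $d_T$-length of the path is at most $\int\|y'\|_y$.

Throughout, a simplicial complex $K$ used as a nerve or as a domain is realized in $\ell^1$ of its vertex set, with the $\ell^1$ distance. Each simplex thus has diameter at most $2$.

\begin{proposition}\label{prop:straight}
Let $K$ be a simplicial complex whose simplices have at most $m$ vertices. Let $x_v\in\Omega$ satisfy $d_H(x_v,x_w)\leq D$ for adjacent vertices $v,w$. Then there is a map $q:K\to\Omega$ with $q(v)=x_v$ that is $8mD$-Lipschitz on every simplex. It sends each simplex $\sigma$ into the convex hull of $\{x_v:v\in\sigma\}$, and it is injective on $\sigma$ if these points are affinely independent.
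\end{proposition}

\begin{proof}
Put $\Lambda=2mD$ if $D\geq1$ and $\Lambda=0$ otherwise. For $t=(t_v)\in K$ define
\begin{equation}\label{eq:q}
\omega(r)=re^{\Lambda r},\qquad y(t)=\sum_v\omega(t_v)x_v,\qquad q(t)=\frac{y(t)}{\ell(y(t))}.
\end{equation}
Within one simplex we have $x_v\leq e^Dx_w$, by \cref{eq:compare}.

Suppose that $D\geq1$. Choose a vertex $w$ with $t_w\geq1/m$, so that $y\geq e^{2D}x_w/m$. If $t_v\leq1/(2m)$, then
\begin{equation*}
\omega'(t_v)x_v\leq(1+D)e^{D}\cdot e^Dx_w\leq m(1+D)y.
\end{equation*}
If $t_v>1/(2m)$, then
\begin{equation*}
\omega'(t_v)x_v=(t_v^{-1}+\Lambda)\,\omega(t_v)x_v\leq2m(1+D)y.
\end{equation*}
In both cases $\|\partial y/\partial t_v\|_y\leq4mD$. So $y$ is $4mD$-Lipschitz for $d_T$, and $q$ is $8mD$-Lipschitz for $d_H$.

Suppose that $D<1$. Then $e^{-D}y\leq x_v\leq e^Dy$, so $\|x_v-y\|_y\leq e^D-1\leq2D$. A tangent vector $\xi$ to the simplex has $\sum_v\xi_v=0$, and the derivative of $y$ along it is $\sum_v\xi_v(x_v-y)$. Hence $q$ is $4D$-Lipschitz.

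Finally, let the $x_v$, $v\in\sigma$, be affinely independent, and let $q(t)=q(t')$. The vectors $(\omega(t_v))$ and $(\omega(t'_v))$ are then proportional. Since $\omega$ is strictly increasing, $\omega(0)=0$, and $\sum t_v=\sum t'_v$, the factor of proportionality is $1$ and $t=t'$.
\end{proof}

\begin{remark}
On an edge, \cref{eq:q} traces the same projective segment as the geodesic through \cref{eq:star}. The exponential weights are needed. With $\Lambda=0$ and $D$ large, the Lipschitz constant near a face can be exponential in $D$.
\end{remark}

\subsection{Comparison with positive definite matrices}
Let $\mathbb{P}_{n+1}$ be the space of real positive definite matrices of size $n+1$, with its Thompson metric $d_\infty(A,B)=\|\log A^{-1/2}BA^{-1/2}\|_\infty$. This metric is bi-Lipschitz to the affine-invariant Riemannian one. Lang and Schlichenmaier \cite{LS} proved that every homogeneous Hadamard manifold has finite Nagata dimension, so $\dim_N(\mathbb{P}_{n+1},d_\infty)<\infty$. We transfer this fact to $\Omega$ by passing from norms to John ellipsoids, a standard comparison that is used for symmetric spaces in \cite{Haettel}.

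\begin{proposition}\label{prop:finite}
There are $N$ and $c$, depending only on $n$, such that for every $s>0$ the space $(\Omega,d_H)$ has a cover of $s$-multiplicity at most $N+1$ by sets of diameter at most $cs$.
\end{proposition}

\begin{proof}
By John's theorem, each $x\in\Omega$ has a matrix $E(x)\in\mathbb{P}_{n+1}$ with
\begin{equation*}
\|\xi\|_x^2\leq\xi^TE(x)\xi\leq(n+1)\|\xi\|_x^2\quad\text{for all }\xi.
\end{equation*}
We have $\|\xi\|_y\leq M(x/y)\|\xi\|_x$, with equality at $\xi=x$. It follows that
\begin{equation*}
\bigl|d_\infty(E(x),E(y))-2d_T(x,y)\bigr|\leq\log(n+1).
\end{equation*}
For $s\geq1$, take a Nagata cover of $\mathbb{P}_{n+1}$ at scale $2s+\log(n+1)$. By \cref{eq:compare}, its preimage under $E$ has the required properties.

For $s<1$, cover $\Omega$ by the balls of radius $s$ about a maximal $s$-separated set. If a set of diameter at most $s$ contains $x$ and meets the ball about $y$, then $d_H(x,y)\leq2s$. This gives $\|y-x\|_x\leq e^{2s}-1\leq7s$ and $y\geq e^{-2}x$. Two distinct such centers satisfy
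\begin{equation*}
s\leq2d_T(y,y')\leq2e^2\|y-y'\|_x.
\end{equation*}
A volume count in the norm $\|\cdot\|_x$ bounds the number of these centers in terms of $n$.
\end{proof}

\section{Lowering the dimension of a cover}
\label{sec:lower}

In this section $(X,d)$ is a proper length space of one of two kinds. Either it is an oriented smooth $n$-manifold whose metric is locally bi-Lipschitz to the Euclidean one in charts, or it is a locally finite $n$-dimensional simplicial complex with its standard path metric. We assume that $n\geq1$.

It is convenient to replace covers by partitions of unity. A \emph{$(k,s,D)$-partition} is a family $\varphi=(\varphi_i)$ of nonnegative functions on $X$ with sum $1$ such that
\begin{itemize}
\item at most $k+1$ of them are nonzero at any point,
\item $\|\varphi(x)-\varphi(y)\|_1\leq d(x,y)/s$ for all $x,y$, and
\item each set $\{\varphi_i>0\}$ has diameter at most $D$.
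\end{itemize}
Its \emph{nerve} is the complex of all subsets of the sets $\supp\varphi(x)=\{i:\varphi_i(x)>0\}$. The nerve has dimension at most $k$, and $\varphi$ maps $X$ into it. The following translation is standard.

\begin{lemma}\label{lem:partition}
A cover of $s$-multiplicity at most $k+1$ by sets of diameter at most $D$ yields a $(k,s/(8k+8),D+s)$-partition. A $(k,s,D)$-partition yields a cover of $s/(k+2)$-multiplicity at most $k+1$ by sets of diameter at most $D$.
\end{lemma}

\begin{proof}
For the first claim, divide the functions $\max\{0,s/2-d(\cdot,U)\}$ by their sum. At most $k+1$ of them are nonzero at a point, each is $1$-Lipschitz, and the sum is at least $s/2$. For the second, take the sets $\{\varphi_i\geq1/(k+1)\}$. If a set of diameter at most $s/(k+2)$ meets one of them, then the corresponding $\varphi_i$ is positive on the whole set.
\end{proof}

We now isolate the properties of the straight simplices that will be used.

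\begin{definition}\label{def:fill}
The space $X$ has \emph{fillings} if for all $m$ and $D>0$ there is $L=L(m,D)>0$ with the following property. Let $K$ be a complex whose simplices have at most $m$ vertices, and let $x_v\in X$ satisfy $d(x_v,x_w)\leq D$ for adjacent $v,w$. Then there is a map $q:K\to X$ such that
\begin{itemize}
\item[\rm(F1)] $q$ is $L$-Lipschitz on every simplex, and $d(q(v),x_v)\leq L$ for every vertex $v$.
\end{itemize}
If $X$ is a manifold, the fillings are \emph{regular} if in addition
\begin{itemize}
\item[\rm(F2)] every open ball of radius $L$ contains the support of a smooth compactly supported $n$-form $\nu$ with $\int_X\nu=1$ and $|\int_\sigma q^*\nu|\leq1$ for all $n$-simplices $\sigma$ of $K$.
\end{itemize}
The fillings are \emph{linear} if $L(m,D)=b_mD$ for constants $b_m$.
\end{definition}

\begin{proposition}\label{prop:step}
Suppose that $X$ has fillings and $k\geq n+1$, or that $X$ has regular fillings and $k\geq n$. Put $m=k+2$. Let $p$ be a $(k+1,s,D)$-partition, and set $L=L(m,2D)$ and $R=12mL$. If $X$ also has a $(k+1,R,D')$-partition $\varphi$, then it has a
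\begin{equation*}
(k,\;s/A_k,\;D'+2D+2L)\text{-partition},
\end{equation*}
where $A_k$ depends only on $k$.
\end{proposition}

The proof occupies \cref{subsec:setup,subsec:primitive,subsec:remove}.

\subsection{Two maps between nerves}
\label{subsec:setup}
Let $K$ be the nerve of $p$ and $\mathcal{N}$ the nerve of $\varphi$, and order the vertices of both. For each vertex $v$ of $K$ choose $x_v$ with $p_v(x_v)>0$. Points belonging to adjacent vertices are at distance at most $2D$. Let $q:K\to X$ be given by \cref{def:fill}, and set
\begin{equation*}
g=\varphi\circ q:K\to\mathcal{N},\qquad\varepsilon=\frac1{4m}=\frac{3L}{R}.
\end{equation*}
On each simplex, $g$ is $L/R$-Lipschitz and varies by less than $\varepsilon$.

For a vertex $v$, let $\kappa(v)$ be an index $i$ that maximizes $g_i(v)$. Then $g_{\kappa(v)}(v)\geq1/m=4\varepsilon$. Consequently
\begin{equation}\label{eq:color}
g_i(a)>3\varepsilon\quad\text{for every simplex $\sigma$, every $a\in\sigma$, and every $i\in\kappa(\sigma)$}.
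\end{equation}
In particular $\kappa(\sigma)\subset\supp g(a)$. So $\kappa$ extends to a simplicial map $K\to\mathcal{N}$, and the homotopy
\begin{equation*}
H(a,t)=(1-t)\kappa(a)+tg(a)
\end{equation*}
takes values in $\mathcal{N}$. It is $2$-Lipschitz in each variable on every prism $\sigma\times[0,1]$.

Our aim is to move $\kappa$ off the interiors of the $(k+1)$-simplices of $\mathcal{N}$. Let $\Delta$ be one of them, and define
\begin{equation*}
\mu(y)=\min_{i\in\Delta}y_i\quad(y\in\mathcal{N}),\qquad W_\Delta=\{x\in X:\mu(\varphi(x))>\varepsilon\}.
\end{equation*}
Since $\Delta$ has the maximal dimension, $\mu(y)>0$ holds exactly on its interior. For a $(k+1)$-simplex $\sigma$ of $K$, put $c_\Delta(\sigma)=\pm1$, according to orientation, if $\kappa$ maps $\sigma$ onto $\Delta$. Put $c_\Delta(\sigma)=0$ otherwise.

\subsection{A bounded integral primitive}
\label{subsec:primitive}

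\begin{lemma}\label{lem:primitive}
There is an integral $k$-cochain $z_\Delta$ on $K$ such that $\delta z_\Delta=c_\Delta$ and $|z_\Delta(\tau)|\leq B_k$ for all $\tau$, where $B_k$ depends only on $k$. Moreover, $z_\Delta(\tau)=0$ unless $q(\tau)$ meets $W_\Delta$.
\end{lemma}

We use Lipschitz singular simplices, over which smooth forms can be integrated and for which Stokes' formula holds. They compute the usual homology and cohomology of open subsets of manifolds and polyhedra; see, for instance, \cite{RS}. For an open set $W\subset X$, let $C^*_W$ consist of the cochains on $X$ that vanish on all simplices missing some compact subset of $W$. The cohomology of $C^*_W$ is $H^*_c(W)$. We need two classical facts, with coefficients in $\Z$ or $\R$. First, $H_c^j(W)=0$ for $j>n$. Second, if $X$ is an oriented manifold, then $H^n_c(W)$ is the direct sum of one copy of the coefficients for each component of $W$, and the coordinates of a form are its integrals over the components.

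\begin{proof}
Write $W=W_\Delta$. We proceed in three steps.

\emph{Step 1: cochains on a sphere.} Let $S$ be the $(k+1)$-sphere, with a base point $*$. Fix a Lipschitz map of degree one from $(\Delta,\partial\Delta)$ to $(S,*)$ that sends $\{\mu\leq3\varepsilon\}$ to $*$. We use the same map for all $\Delta$, identified with the standard simplex by the vertex order. Extending by $*$ gives $\pi:\mathcal{N}\to S$, whose Lipschitz constant depends only on $k$.

Let $\theta$ be an integral cocycle on $(S,*)$ that takes the value $1$ on the fundamental class. Let $\beta$ be the real cocycle given by integrating the volume form of total mass $1$. These are cohomologous over $\R$, so
\begin{equation*}
\theta-\beta=\delta\alpha
\end{equation*}
for some real $k$-cochain $\alpha$ on $(S,*)$. All three cochains vanish on constant simplices at $*$. No bound on $\theta$ or $\alpha$ will be needed.

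\emph{Step 2: cochains on $X$.} Put $f=\pi\circ\varphi$. This map equals $*$ outside the compact set $\{\mu\circ\varphi\geq3\varepsilon\}$, which lies in $W_1=\{\mu\circ\varphi>2\varepsilon\}\subset W$. Hence $f^*\theta$ and $f^*\alpha$ belong to $C^*_{W_1}$. Since $f$ is Lipschitz and $n<k+1$, the set $f(X)$ has measure zero in $S$. The area formula gives $f^*\beta=0$, and so $\delta f^*\alpha=f^*\theta$.

We claim that there are cochains $\zeta,u\in C^k_W$ and $\xi\in C^{k-1}_W$, with $\zeta$ integral, such that
\begin{equation}\label{eq:split}
\delta\zeta=f^*\theta,\qquad f^*\alpha=\zeta+\delta\xi+u,\qquad|u(q\tau)|\leq1
\end{equation}
for every $k$-simplex $\tau$ of $K$. Because $H_c^{k+1}(W_1;\Z)=0$, we have $f^*\theta=\delta\zeta_0$ for an integral $\zeta_0\in C^k_{W_1}$. Then $f^*\alpha-\zeta_0$ is a real cocycle in $C^k_{W_1}$. If $k>n$, it is a coboundary, and \cref{eq:split} holds with $\zeta=\zeta_0$ and $u=0$.

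If $k=n$, then $X$ is a manifold with regular fillings. The class of $f^*\alpha-\zeta_0$ in $H^n_c(W;\R)$ has finitely many nonzero coordinates $r_U$. Each belongs to a component $U$ of $W$ that contains a point $x_U\in W_1$. The ball $B(x_U,3L)$ is connected, and it lies in $W$ because $3L/R=\varepsilon$. It therefore lies in $U$. Let $\nu_U$ be the form given by (F2) for $B(x_U,L)$, and put
\begin{equation*}
u=\sum_U(r_U-\lfloor r_U\rfloor)\,\nu_U .
\end{equation*}
Add to $\zeta_0$ an integral cocycle in $C^n_W$ with coordinates $\lfloor r_U\rfloor$, and call the sum $\zeta$. Then $f^*\alpha-\zeta-u$ is a coboundary in $C^*_W$. The set $q(\tau)$ has diameter at most $2L$, so it lies in $U$ if it meets the support of $\nu_U$. At most one term of $u$ thus contributes to $u(q\tau)$, and (F2) gives $|u(q\tau)|\leq1$. This proves the claim.

\emph{Step 3: cochains on $K$.} Let $P$ be the prism operator of the homotopy $\pi\circ H$. It sends simplicial chains of $K$ to Lipschitz chains of $S$, and
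\begin{equation}\label{eq:prism}
\partial P+P\partial=(fq)_\#-(\pi\kappa)_\#.
\end{equation}
For a $k$-simplex $\tau$, the chain $P\tau$ is a signed sum of $k+1$ simplices whose Lipschitz constants depend only on $k$. Hence
\begin{equation}\label{eq:volume}
|\beta(P\tau)|\leq V_k
\end{equation}
for a constant $V_k$ that depends only on $k$.

Define an integral $k$-cochain and a real $(k-1)$-cochain on $K$ by
\begin{equation*}
z_0=q^*\zeta-\theta\circ P,\qquad w=\alpha\circ P-q^*\xi .
\end{equation*}
For a $(k+1)$-simplex $\sigma$ we have $\theta(\pi\kappa\sigma)=c_\Delta(\sigma)$. Applying the cocycle $\theta$ to \cref{eq:prism} therefore gives $\delta z_0=c_\Delta$.

For a $k$-simplex $\tau$, the image $\kappa(\tau)$ misses the interior of $\Delta$, so $\alpha(\pi\kappa\tau)=0$. Applying $\alpha$ to \cref{eq:prism} and using \cref{eq:split}, we find
\begin{align*}
\alpha(P\partial\tau)&=(f^*\alpha)(q\tau)-\theta(P\tau)+\beta(P\tau)\\
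&=z_0(\tau)+\xi(q\partial\tau)+u(q\tau)+\beta(P\tau).
\end{align*}
In other words,
\begin{equation}\label{eq:real}
z_0-\delta w=-q^*u-\beta\circ P .
\end{equation}
The right side is bounded by $1+V_k$. Now set $z_\Delta=z_0-\delta\lfloor w\rfloor$. This cochain is integral and satisfies $\delta z_\Delta=c_\Delta$. It differs from \cref{eq:real} by $\delta(w-\lfloor w\rfloor)$, so it is bounded by $B_k=V_k+k+2$.

It remains to check the support. Let $\sigma$ be a simplex with $q(\sigma)\cap W=\emptyset$. Then some $i\in\Delta$ has $g_i\leq2\varepsilon$ on all of $\sigma$. By \cref{eq:color}, $i\notin\kappa(\sigma)$. Thus $H_i\leq2\varepsilon$ on $\sigma\times[0,1]$, and $\pi\circ H$ equals $*$ there. The cochains $q^*\zeta$ and $q^*\xi$ also vanish on such simplices. Hence so do $z_0$, $w$, and $\lfloor w\rfloor$. Since the faces of such a simplex have the same property, so does $z_\Delta$.
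\end{proof}

\subsection{Removing the top simplices}
\label{subsec:remove}

\begin{proof}[Proof of \cref{prop:step}]
Say that a simplex $\sigma$ of $K$ \emph{belongs to} $\Delta$ if $z_\Delta(\tau)\neq0$ for some $k$-dimensional face $\tau$ of $\sigma$, possibly $\sigma$ itself. In that case $q(\sigma)$ meets $W_\Delta$, so $g$ maps all of $\sigma$ into the interior of $\Delta$. Hence $\sigma$ belongs to at most one $\Delta$, and $\kappa(\sigma)\subset\Delta$ by \cref{eq:color}.

We construct a map $G$ from $K$ to the $k$-skeleton of $\mathcal{N}$. On a simplex that belongs to no $\Delta$, set $G=\kappa$. This is permitted, since all the $c_\Delta=\delta z_\Delta$ vanish on such a simplex, and $\kappa$ therefore maps it into the $k$-skeleton.

If a $k$-simplex $\tau$ belongs to $\Delta$, then $\kappa$ maps it into the $k$-sphere $\partial\Delta$. Choose a Lipschitz map $G:\tau\to\partial\Delta$ that agrees with $\kappa$ on $\partial\tau$ and for which the cycle $G|_\tau-\kappa|_\tau$ represents $-z_\Delta(\tau)[\partial\Delta]$.

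If a $(k+1)$-simplex $\sigma$ belongs to $\Delta$, then $G$ is now defined on $\partial\sigma$, with values in $\partial\Delta$. Its degree is
\begin{equation*}
c_\Delta(\sigma)-\delta z_\Delta(\sigma)=0.
\end{equation*}
By Hopf's theorem it extends to a map $\sigma\to\partial\Delta$, which may be taken Lipschitz.

Identify all simplices with standard ones by the vertex orders. Each choice above can be made to depend only on the restriction of $\kappa$ to the simplex and on the values of $z_\Delta$ on its $k$-faces. By \cref{lem:primitive}, there are only finitely many such data for a given $k$. So $G$ is $A$-Lipschitz on every simplex, for some $A\geq1$ that depends only on $k$.

It follows that $G$ is $2A$-Lipschitz on $K$. Indeed, two points $a,b$ with disjoint supports are at distance $2$, which is the largest distance in $\mathcal{N}$. Otherwise their coordinatewise minimum, rescaled to have sum $1$, shares a simplex with each of them and lies within $\|a-b\|_1$ of each.

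Put $\psi=G\circ p$. At most $k+1$ coordinates of $\psi$ are nonzero at any point, and $\psi$ is $2A/s$-Lipschitz. Suppose that $\psi_i(x)>0$, and let $\sigma=\supp p(x)$. Then either $i\in\kappa(\sigma)$, or $i$ is a vertex of the simplex $\Delta$ to which $\sigma$ belongs. In both cases $\varphi_i(q(v))>0$ for every vertex $v$ of $\sigma$. Since $d(x,q(v))\leq D+L$, the set $\{\psi_i>0\}$ has diameter at most $D'+2D+2L$. The proposition holds with $A_k=2A$.
\end{proof}

Repeating the step gives the main result of this section.

\begin{theorem}\label{thm:general}
Let $X$ have fillings and finite asymptotic dimension. Then $\asdim X\leq n+1$. If $X$ is a manifold and the fillings are regular, then $\asdim X\leq n$. If the fillings are linear and $\dim_NX<\infty$, the same bounds hold for $\dim_NX$. The resulting constant depends only on $n$, the $b_m$, and the multiplicity and constant of the initial covers.
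\end{theorem}

\begin{proof}
By \cref{lem:partition}, $\asdim X\leq k$ holds if and only if there is a $(k,s,D(s))$-partition for every $s$. Likewise, $\dim_NX\leq k$ holds if and only if $D(s)$ can be taken proportional to $s$. \Cref{prop:step} passes from $k+1$ to $k$ whenever $k$ is in the stated range. If the fillings are linear and $D(s)$ is proportional to $s$, then so are $L$, $R$, and $D'=D(R)$. Downward induction on $k$ completes the proof.
\end{proof}

\section{The dimension theorems}
\label{sec:dimension}

\subsection{Hilbert geometries}

\begin{theorem}\label{thm:hilbert}
For every bounded convex domain $\Omega\subset\R^n$ with its Hilbert metric,
\begin{equation*}
\asdim\Omega=\dim_N\Omega=n.
\end{equation*}
The constant in the definition of $\dim_N\Omega$ can be chosen to depend only on $n$.
\end{theorem}

\begin{proof}
\Cref{prop:straight} gives (F1) with $L=8mD$. For (F2), let $\nu$ be any nonnegative smooth $n$-form of total mass $1$ with compact support in the given ball. On an $n$-simplex $\sigma$, either $q$ is injective or its image lies in a hyperplane. In both cases the area formula gives $|\int_\sigma q^*\nu|\leq1$. So $\Omega$ has regular linear fillings. \Cref{prop:finite,thm:general} now give $\dim_N\Omega\leq n$, with a constant that depends only on $n$.

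The lower bound is the usual degree argument. Suppose that there is an $(n-1,s,D)$-partition $p$ with nerve $K$, and construct $q:K\to\Omega$ as in \cref{subsec:setup}. The map $h=q\circ p$ is continuous, because $\supp p(x)\subset\supp p(y)$ for $y$ near $x$. It moves points by at most some $\rho<\infty$. Given $y\in\Omega$, let $B$ be the closed ball of radius $\rho+1$ about $y$, which is a convex body. For $x\in\partial B$, the segment from $x$ to $h(x)$ misses $y$. Hence $h|_B$ has degree one at $y$, and $h$ is surjective.

On the other hand, $K$ is countable, since a point-finite family of nonempty open subsets of $\Omega$ is countable. The image of $h$ thus lies in countably many Lipschitz images of simplices of dimension less than $n$, and it has measure zero. This contradiction shows that $\asdim\Omega\geq n$.
\end{proof}

\begin{remark}
By Yu's theorem \cite{Yu}, every Hilbert geometry satisfies the coarse Baum--Connes conjecture. For this consequence \cref{prop:finite} is enough.
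\end{remark}

\begin{remark}
The map $x\mapsto(x/\ell(x),\log\ell(x))$ is bi-Lipschitz from $(C^\circ,d_T)$ onto $\Omega\times\R$. Nagata dimension is subadditive for products and is at least the topological dimension \cite{LS}. Hence the Thompson geometry of any cone $C\subset\R^{n+1}$ as above has Nagata dimension $n+1$.
\end{remark}

\subsection{Aspherical manifolds and complexes}
For asymptotic dimension the fillings need not be linear. In the presence of a cocompact group action they exist automatically.

\begin{theorem}\label{thm:aspherical}
Let $n\geq1$, and let $\Gamma$ be a group with $\asdim\Gamma<\infty$.
\begin{enumerate}
\item If $\Gamma$ is the fundamental group of a closed smooth aspherical $n$-manifold, then $\asdim\Gamma=n$.
\item If $\Gamma$ is the fundamental group of a finite aspherical simplicial complex of dimension $n$, then $\asdim\Gamma\leq n+1$.
\end{enumerate}
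\end{theorem}

\begin{proof}
Let $X$ be the universal cover, with a lifted Riemannian metric or the standard path metric. It is contractible and quasi-isometric to $\Gamma$. Fix $o\in X$.

For each tuple $(\gamma_0,\dots,\gamma_j)$ in $\Gamma$, choose a Lipschitz singular simplex with vertices $\gamma_0o,\dots,\gamma_jo$, equivariantly and compatibly with faces. This is possible by induction on $j$. The group acts freely on tuples, and a Lipschitz map of a sphere into $X$ extends to a Lipschitz map of the ball. There are only finitely many orbits of tuples of a given length and bounded diameter. So the Lipschitz constants are bounded in terms of the length and the diameter.

Given $K$ and points $x_v$ as in \cref{def:fill}, order the vertices. Choose $\gamma_vo$ within the diameter of $X/\Gamma$ of $x_v$, and assemble $q$ from the chosen simplices. This proves (F1), and \cref{thm:general} gives the second claim.

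If $X$ is a manifold, it is orientable. The $n$-simplices $q|_\sigma$ have volume, counted with multiplicity, at most some $V=V(m,D)>0$. Since $X$ is noncompact and the action is cocompact, the volumes of balls tend to infinity uniformly with the radius. After enlarging $L$, every ball of radius $L$ supports a smooth compactly supported function $0\leq\chi\leq1$ with $\int\chi\geq V$. The form $\nu=\chi\,d\mathrm{vol}/\int\chi$ satisfies (F2). \Cref{thm:general} gives $\asdim\Gamma\leq n$. Finally, $n=\cd\Gamma\leq\asdim\Gamma$ by \cite{Dr}.
\end{proof}

\begin{corollary}\label{cor:groups}
If $\Gamma$ has a finite classifying space, $\cd\Gamma\geq3$, and $\asdim\Gamma<\infty$, then
\begin{equation*}
\cd\Gamma\leq\asdim\Gamma\leq\cd\Gamma+1.
\end{equation*}
In particular, the mapping class group of a closed orientable surface of genus $g\geq2$ has asymptotic dimension $4g-5$ or $4g-4$.
\end{corollary}

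\begin{proof}
Such a group has a finite classifying space of dimension $\cd\Gamma$ \cite[Theorem VIII.7.1]{Brown}, which may be taken simplicial. Apply \cref{thm:aspherical} and the lower bound of \cite{Dr}. The mapping class group has a subgroup of finite index with a finite classifying space and cohomological dimension $4g-5$ \cite{Harer}. Its asymptotic dimension is finite by \cite{BBF}.
\end{proof}

For comparison, the upper bound for mapping class groups in \cite{BHS} is quadratic in the genus.

\section{Conclusion}

Order intervals and straight simplices determine the asymptotic and Nagata dimensions of every finite-dimensional Hilbert geometry. The dimension reduction that they led to needs only controlled fillings, and it rules out any finite excess of asymptotic dimension for closed smooth aspherical manifolds. For complexes our result falls one unit short of the expected equality. The loss occurs only in Step 2 of \cref{lem:primitive}, where the top cohomology of an open subset of a manifold is generated by its components. A substitute for that fact would give $\asdim\Gamma=\cd\Gamma$ in \cref{cor:groups}, and with it the exact value for mapping class groups.

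\end{document}
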